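# Ideals in Deligne's category Rep(GL_δ) in positive characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** Comes classified the ideals of Deligne's category $\underline{\mathrm{Rep}}(GL_\delta)$ in characteristic zero: they correspond to super vector spaces. We treat every characteristic $p>0$. The nonzero prime ideals correspond to the semisimple objects of dimension $\delta$ in the higher Verlinde category $\mathrm{Ver}_{p^\infty}$, and every nonzero proper ideal is uniquely an irredundant finite intersection of them. We also classify the prime ideals and cells of tilting modules for $GL_N$, for all $N$ and $p$, and prove Coulembier's conjectured classification of T-indecomposable inductive systems.

## 1. Introduction

Let $k$ be algebraically closed. Let $\mathcal D_\delta=\underline{\mathrm{Rep}}(GL_\delta)$ be the universal $k$-linear additive Karoubian rigid symmetric monoidal category on an object $E$ of dimension $\delta\in k$ [De].

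An *ideal* is a class of objects closed under isomorphisms, finite direct sums, summands, and tensoring with arbitrary objects. A proper ideal is *prime* if it contains $M$ or $M'$ whenever it contains $M\otimes M'$. We write $\langle M\rangle$ for the ideal generated by $M$. Two indecomposables lie in the same *cell* if they generate the same ideal.

### Previous results

In characteristic zero, Comes [C] proved that the nonzero proper ideals of $\mathcal D_\delta$ are the kernels of the functors $E\mapsto k^{m|n}$ with $m-n=\delta$. They are prime and form a chain. Coulembier [Co1] extended this to tensor ideals of morphisms and to the generic quantum deformation.

In characteristic $p$ the problem is tied to the ideals of the category $\mathrm{Tilt}\,GL_N$ of tilting modules. To my knowledge, these were classified only for $N\le3$; see [An, Co1, Co3]. Achar, Hardesty and Riche [AHR] conjectured, for $p$ above the Coxeter number, a recursive description of cells by nilpotent orbits and cells of their reductive centralizers.

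For symmetric groups, the minimal inductive systems were classified in [BaK] for $p>2$ and in [Co3] for $p=2$. Coulembier [Co2, Conjecture 5.1.2] conjectured that T-indecomposable inductive systems correspond to semisimple objects of the category $\mathrm{Ver}_{p^\infty}$ of [BEO]. He proved this for systems of length at most three [Co3].

### New results

From now on $\operatorname{char}k=p>0$. For $Y\in\mathrm{Ver}_{p^\infty}$ of dimension $\delta$, let $\mathcal I(Y)$ be the class of objects killed by the tensor functor $\mathcal D_\delta\to\mathrm{Ver}_{p^\infty}$, $E\mapsto Y$.

**Theorem A.** If $\delta\notin\mathbb F_p$, then $\mathcal D_\delta$ has no nonzero proper ideals. If $\delta\in\mathbb F_p$, then:

1. $Y\mapsto\mathcal I(Y)$ is a bijection from isomorphism classes of semisimple objects of dimension $\delta$ in $\mathrm{Ver}_{p^\infty}$ to nonzero prime ideals of $\mathcal D_\delta$.
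2. Every nonzero proper ideal is, in exactly one way, an intersection of finitely many pairwise incomparable ideals $\mathcal I(Y)$.
3. Cells are in bijection with multiplicity-free semisimple $Y$ of dimension $\delta$. The cell of $M$ corresponds to $Y$ when $\mathcal I(Y)$ is the largest ideal not containing $M$.

To make these ideals explicit, define a *type* to be a finite multiset $X$ of integer sequences $(d_0,d_1,\dots)$ with $1\le d_r\le p$ and $d_r=1$ for large $r$. Its *size* is $|X|=\sum_{d\in X}\prod_r d_r$. It is *reduced* if no member has $d_0=p$. Let $g_X$ be the multiset of the $|X|$ complex numbers
$$\exp\Big(\pi i\sum_{r\ge0}h_r/p^{r+1}\Big),\qquad d\in X,\quad h_r\in\{1-d_r,\,3-d_r,\dots,d_r-1\}.$$

Let $\Omega_N$ be the set of $N$-element multisets in $\mathbb C^\times$. Formal characters of $GL_N$-modules are functions on $\Omega_N$. For $g\in\Omega_N$, let $P(g)$ be the largest ideal of $\mathrm{Tilt}\,GL_N$ all of whose characters vanish at $g$.

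**Theorem B.** For all $N$ and $p$, the map $X\mapsto P(g_X)$ is a bijection from types of size $N$ to prime ideals of $\mathrm{Tilt}\,GL_N$. Every proper ideal is a finite intersection of primes. Cells correspond to multiplicity-free types, by the rule in Theorem A(3).

Semisimple objects $Y$ correspond to reduced types $X$. We will see that $M\in\mathcal I(Y)$ exactly when the character of the $GL_{|X|}$-module attached to $M$ vanishes at $g_X$. Section 7 deduces the bijection conjectured by Coulembier.

We do not give a closed combinatorial formula for all inclusions between primes; Proposition 5.1 gives partial criteria. We obtain the recursive parametrization of cells predicted in [AHR] for $GL_N$, but do not compare it with the Lusztig–Vogan bijection.

The main step, Theorem 4.1, generalizes the character form of Donkin's tensor product formula. Its use of imaginary KLR modules is inspired by work on RoCK blocks [Tu, EK] and rests on results of Kleshchev and Muth [KM].

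## 2. Standard facts

We freely use the basic theory of tilting modules [J, II.E], including stability under tensor products and restriction to Levi subgroups, and the linkage principle. Write $t_\mu=\operatorname{ch}T(\mu)$. If a partition $\mu$ has more rows than there are variables, set $t_\mu=0$. Write $\mu'$ for the transpose, $s_\mu$ for the Schur function, and $\ell_\mu$ for the character of the simple polynomial module $L(\mu)$ in infinitely many variables.

**(F1)** For $SL_2$, the value of $\operatorname{ch}T(a)$ at $e^{\pi i/p^r}$ is positive if $a<p^r-1$ and zero otherwise. In the first case every Weyl factor contributes positively. In the second, the character is divisible by that of the $r$th Steinberg module.

**(F2)** Donkin's formula [Do] states
$$\prod_{i,j}(1+x_i\xi_j)=\sum_\mu t_\mu(x)\ell_{\mu'}(\xi).$$
Equivalently, the elementary symmetric functions satisfy $e_{a_1}e_{a_2}\cdots=\sum_\mu\dim L(\mu')_a\,t_\mu$. Steinberg's theorem gives $\ell_{\alpha+p\gamma}(\xi)=\ell_\alpha(\xi)\ell_\gamma(\xi^p)$ for $p$-restricted $\alpha$.

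**(F3)** For $N\equiv\delta\pmod p$, let $F_N:\mathcal D_\delta\to\mathrm{Tilt}\,GL_N$ send $E$ to the natural module $V$. This functor is full, and it is injective on any given Hom space for large $N$ [DP]. It therefore sends indecomposables to indecomposables or zero, and keeps non-isomorphic surviving indecomposables distinct.

Let $\mathcal S$ be the additive Karoubian subcategory generated by the $E^{\otimes r}$. It does not depend on $\delta$. Its indecomposables are $M_\mu=\varepsilon_\mu E^{\otimes r}$, where $\mu\vdash r$ is $p$-regular and $\varepsilon_\mu\in kS_r$ is a primitive idempotent for the simple module $D^\mu$. We have $F_NM_\mu=T(\mu)$ if $\mu$ has at most $N$ rows, and $F_NM_\mu=0$ otherwise [BK1].

**(F4)** Put $St_r=T((p^r-1)(N-1,\dots,1,0))$. Its character is $\prod_{i<j}(x_i^{p^r}-x_j^{p^r})/(x_i-x_j)$. Every nonzero ideal of $\mathrm{Tilt}\,GL_N$ contains $St_r$ for large $r$, because $T(\mu+\nu)$ is a summand of $T(\mu)\otimes T(\nu)$.

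**Lemma 2.1.** In these rigid categories, $M'\in\langle M\rangle$ if and only if evaluation $M^*\otimes M\otimes M'\to M'$ is a split epimorphism. If $M'\in\mathcal D_\delta$ is indecomposable and $F_NM'\ne0$, then
$$M'\in\langle M\rangle\iff F_NM'\in\langle F_NM\rangle.$$

*Proof.* Evaluation splits for $M'=M\otimes U$ by the duality axiom, and hence for summands of such objects. The converse is clear. For the second assertion, lift a splitting by fullness. The resulting endomorphism of $M'$ is not nilpotent, so it is invertible. ∎

In particular, an ideal containing a positive tensor power of $M$ contains $M$.

## 3. Characters and a loop algebra

### The module of characters

Put $A=\mathbb C[x^{\pm1}]$, $z=x^p$ and $O=\mathbb C[z^{\pm1}]$. The elements $v_d=x^{p-d}$, $1\le d\le p$, form an $O$-basis of $A$. The Lie algebra $\mathfrak g=\operatorname{End}_O(A)=\mathfrak{gl}_p(O)$ acts on $\Lambda=\bigwedge^N_{\mathbb C}A$.

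Identify $\Lambda$ with the antisymmetric Laurent polynomials in $N$ variables. Put $\Delta=x^{N-1}\wedge\dots\wedge1$ and $[T]=\Delta\operatorname{ch}T$. Thus $\Delta s_\mu$ is the wedge of the monomials $x^{\mu_j+N-j}$, and $x^a\in\mathfrak g$ acts as multiplication by the $a$th power sum.

The weight space $\Lambda_\nu$, for $\nu\in\mathbb Z^p$, is spanned by wedges with $\nu_d$ factors in $Ov_d$. By linkage, $[T]$ is a weight vector for indecomposable $T$. Let $\mathcal B_\nu$ consist of the tilting modules with $[T]\in\Lambda_\nu$. Write $\nu\le n$ if $\nu_1+\dots+\nu_d\le n_1+\dots+n_d$ for all $d$.

For $i\in\mathbb Z/p$, let $f_i\in\mathfrak g$ send $x^b$ to $x^{b+1}$ if $b+1\equiv i$, and to $0$ otherwise. For a word $\mathbf i=i_1\cdots i_r$, put $f_{\mathbf i}=f_{i_r}\cdots f_{i_1}$. The *content* $\beta=(\beta_i)$ of a word counts its letters. Then
$$f_{\mathbf i}\text{ changes }\nu_1+\dots+\nu_d\text{ by }\beta_{p-d}-\beta_0\qquad(1\le d<p).\tag{1}$$

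The weight components of $x$ and $x^{-1}$ are the Chevalley generators of $\mathfrak{sl}_p(O)$. So a weight-graded subspace of $\Lambda$ stable under $x^{\pm1}$ is an $\mathfrak{sl}_p(O)$-submodule. For an ideal $I$, the span $[I]$ of the $[T]$, $T\in I$, is also stable under all $z^a$. It is therefore a $\mathfrak g$-submodule.

### Shapes

A *shape* is a sequence $n_1\ge\dots\ge n_p\ge0$ with sum $N$. Set $n_{p+1}=0$ and
$$m_d=n_d-n_{d+1},\qquad Z=\prod_{d=1}^pGL_{m_d}.$$
Let $R(Z)$ be the complexified character ring of $Z$, and let $u_d$ be the set of variables of its $d$th factor.

Let $\rho$ be the partition such that $\Delta_n:=\Delta s_\rho$ is, up to sign, the wedge of the $z^av_d$ with $0\le a<n_d$. By the abacus, $\rho$ is a $p$-core. A partition $\mu$ with at most $N$ rows has $\Delta s_\mu\in\Lambda_n$ exactly when its core is $\rho$. In particular $[T(\rho)]=\Delta_n$.

The space $\Lambda_n=\bigotimes_d\bigwedge^{n_d}(Ov_d)$ is free on $\Delta_n$ over the Laurent polynomials that are symmetric in each of $p$ sets of variables $z_d$, of sizes $n_d$. Define $\psi=\psi_n:\Lambda\to R(Z)$ to be zero on the other weight spaces, and put
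$$\psi(F\Delta_n)=F\big|_{z_d=\bigcup_{c\ge d}(-1)^{c-1}u_c}.$$

Now let $g\in\Omega_N$. For $\zeta\in\mathbb C^\times$, order the multiplicities in $g$ of the $p$th roots of $\zeta$ as $k_1(\zeta)\ge\dots\ge k_p(\zeta)$, and set $k_{p+1}(\zeta)=0$. Let $g_d$ be the multiset containing $(-1)^{d-1}\zeta$ with multiplicity $k_d(\zeta)-k_{d+1}(\zeta)$. The *shape of $g$* is given by $n_d=\sum_\zeta k_d(\zeta)$. Then $|g_d|=m_d$, so elements of $R(Z)$ can be evaluated at $g_\bullet=(g_1,\dots,g_p)$.

Put $\mathrm{ev}_g(\Delta F)=F(g)$.

**Lemma 3.1.** Let $g$ have shape $n$, and let $K\subset\Lambda$ be an $\mathfrak{sl}_p(O)$-submodule. Then $\mathrm{ev}_g(K)=0$ if and only if $\psi(K)$ vanishes at $g_\bullet$.

*Proof.* Let $q=\prod_{a\in g}(x-a)$, and let $\pi:A\to Q=A/qA$ be the projection. Then $\mathrm{ev}_g$ is the map $\bigwedge^N\pi:\Lambda\to\bigwedge^NQ$, computed in the basis $x^{N-1},\dots,1$ of $Q$. This is the Vandermonde formula for distinct roots, and follows in general by continuity.

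Put $q_d=\prod_\zeta(z-\zeta)^{k_d(\zeta)}$. Since $z-a^p$ is a local parameter at $x=a$, we have $Q\cong\bigoplus_dO/q_d$ as $O$-modules. Let
$$\pi_0:\bigoplus_dOv_d\to\bigoplus_dO/q_d$$
be the diagonal projection. The map $\bigwedge^N\pi_0$ vanishes off $\Lambda_n$. Applying the first paragraph to each $Ov_d$ shows that it is a nonzero multiple of $\psi(-)(g_\bullet)$.

Both $\pi$ and $\pi_0$ factor through $\bar A=(O/q_1)^p$. The ring $O/q_1$ is a product of local Artin rings. By uniqueness of projective covers, $\pi=\pi_0\gamma$ for some $\gamma\in GL_p(O/q_1)$.

Write $\gamma$ as a diagonal matrix times a product of elementary matrices. The diagonal matrix only rescales $\bigwedge^N\pi_0$. Each elementary matrix acts on $\bigwedge^N\bar A$ as the exponential of a nilpotent element of $\mathfrak{sl}_p(O)$, so it preserves the image of $K$. The lemma follows. ∎

Consequently, for an ideal $I$,
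$$I\subset P(g)\iff\psi[T](g_\bullet)=0\text{ for all }T\in I.\tag{2}$$

### Strings

For $1\le c\le p$, put $\sigma_c=\{e^{\pi ih/p}:h=1-c,3-c,\dots,c-1\}$. Let $(c_s)$ be a list in which each $d$ occurs $m_d$ times. Define
$$g(y)=\bigcup_sy_s\sigma_{c_s},\qquad\mathcal N_n=\{T:\operatorname{ch}T(g(y))=0\text{ for all }y\}.$$
Call $y$ *generic* if the numbers $\zeta_s=(-1)^{c_s-1}y_s^p$ are distinct. Then $g(y)$ has shape $n$, and $g(y)_d=\{y_s^p:c_s=d\}$.

For $1\le d<p$, put $j=p-d$ and
$$\mathbf i^d=(0,1,\dots,j-1,\ p-1,p-2,\dots,j+1,\ j).$$
Let $\mathbf i^d(a)$ be obtained by repeating each letter $a$ times in place.

**Lemma 3.2.**

(a) $\mathcal N_n$ is an ideal. It contains $\mathcal B_\nu$ unless $\nu\le n$, is killed by $\psi$, and lies in $P(g)$ for every $g$ of shape $n$.

(b) For $T\in\mathcal B_n$ and $g=g(y)$ with $y$ generic, $\operatorname{ch}T(g)=s_\rho(g)\,\psi[T](g_\bullet)$. The function $s_\rho(g(y))$ is not identically zero.

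(c) For $v\in\Lambda_n$, we have $\psi(U(\mathfrak g)v)=R(Z)\psi(v)$.

(d) For $v\in\Lambda_n$, we have $\psi(f_{\mathbf i^d(a)}v)=(a!)^p\,e_a(u_d)\,\psi(v)$.

*Proof.* For $c\le p$, tilting $GL_c$-modules restrict to tilting $SL_2$-modules along $\mathrm{Sym}^{c-1}$. Indeed, $\mathrm{Sym}^{c-1}k^2$ is tilting, and each of its nonzero exterior powers is trivial or a summand of a tensor power. By Levi restriction and (F1), $\operatorname{ch}T(g(y))$ is a Laurent polynomial in $y$ with nonnegative coefficients. Hence $\mathcal N_n$ is an ideal.

Take $y$ generic and $g=g(y)$. Put $A_s=A/(z-\zeta_s)A$, and consider the $\mathfrak g$-map
$$\Lambda\to{\textstyle\bigwedge^N}\Big(\bigoplus_sA_s\Big)\to W:=\bigotimes_s{\textstyle\bigwedge^{c_s}}A_s.$$
The maps $\pi$ and $\pi_0$ of Lemma 3.1 come from $c_s$-dimensional quotients of the $A_s$. So both $\mathrm{ev}_g$ and $\psi(-)(g_\bullet)$ factor through $W$. All weights of $W$ are $\le n$. The space $W_n$ is the line spanned by $\omega=\bigotimes_s\omega_s$, where $\omega_s=v_1\wedge\dots\wedge v_{c_s}$.

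This proves the assertion about $\mathcal B_\nu$ and the formula in (b). By (2) and density, $\psi$ kills $\mathcal N_n$. Applying (2) again finishes (a). Since $\psi[T(\rho)]=1$, we have $T(\rho)\notin\mathcal N_n$, which finishes (b).

For (c), only the weight zero part of $U(\mathfrak g)$ matters. By (a), strictly upper triangular matrices send $v$ into the submodule $[\mathcal N_n]$, which $\psi$ kills. By the PBW theorem, only diagonal matrices remain. The element $z^aE_{dd}$ multiplies by the $a$th power sum in $z_d$. The images of these power sums, for $a\in\mathbb Z$, generate $R(Z)$.

For (d), we compute the eigenvalue of $f_{\mathbf i^d(a)}$ on $\omega$. Each $f_i$ squares to zero on each factor of $W$. Thus $f_i^a/a!$ is the sum of the operators applying $f_i$ to $a$ distinct factors. To return to its original weight, a factor must receive either no letters or the whole word $\mathbf i^d$.

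The last letter of $\mathbf i^d$ replaces $v_{d+1}$ by $v_d$, so $f_{\mathbf i^d}\omega_s=0$ unless $c_s=d$. In that case $\omega_s=x^{p-1}\wedge\dots\wedge x^j$, and
$$f_{\mathbf i^d}\omega_s=\zeta_s\,x^j\wedge x^{p-1}\wedge\dots\wedge x^{j+1}=y_s^p\,\omega_s.$$
The eigenvalue is therefore $(a!)^pe_a(g_d)$. Density gives (d). ∎

## 4. The reduction theorem

**Theorem 4.1.** For indecomposable $T\in\mathcal B_n$, either $\psi[T]=0$, or $\psi[T]$ is the character of an indecomposable tilting $Z$-module $\Psi T$. Every indecomposable tilting $Z$-module arises from exactly one $T$.

### Results on KLR algebras

We use the KLR algebras $R_\beta$ of type $A^{(1)}_{p-1}$ over $k$. Modules are finite-dimensional and graded, and we ignore grading shifts. A *word of $M$* is a word $\mathbf i$ with $1_{\mathbf i}M\ne0$. The character of an induction product $M\circ M'$ is the shuffle product of the characters [KL]. Put $\eta=(1,\dots,1)$, the null root.

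**(K1)** The blocks of $kS_r$ are level one cyclotomic quotients of the $R_\beta$ [BK2]. We give the box in row $a$ and column $b$ the residue $b-a+N$. The $\mathbf i$-word space of a Specht module has dimension equal to the number of its standard tableaux with residue sequence $\mathbf i$. Hence $[1_{\mathbf i}V^{\otimes r}]=f_{\mathbf i}\Delta$.

**(K2)** The complexified Grothendieck group of projective modules of all the $kS_r$ is the basic $\widehat{\mathfrak{sl}}_p$-module, with $f_i$ acting by $i$-induction [K1, Chapter 9]. Its weight spaces are the blocks. The weight spaces with a given core are generated from the extremal vector of that core by the negative part of the homogeneous Heisenberg algebra [Ka, §12.13]. In particular, they are spanned by monomials in the $f_i$ applied to that vector.

**(K3)** Fix a balanced convex order. Every simple KLR module is the head of an ordered product of real cuspidal modules and a simple imaginary module [KM, Theorem 1]. The real factors before the imaginary one have contents $\alpha+a\eta$, and those after it have contents $-\alpha+a\eta$, with $\alpha$ a positive finite root.

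Call a word *admissible* if the content $\beta$ of each prefix satisfies $\beta_i\le\beta_0$ for all $i$. A simple $R_{w\eta}$-module with only admissible words is imaginary. Otherwise its ordered product would start with a factor of content $\alpha+a\eta$, and adjunction would give an inadmissible word.

**(K4)** For $1\le d<p$ there is a minuscule $R_\eta$-module $\mathsf L_d$, of color $p-d$. Its words begin with $0$ and end with $p-d$, and $\mathbf i^d$ is an extremal word [K2, §5; EK, §4]. The simple imaginary modules are, without repetition,
$$\mathsf L(\lambda)=\mathsf L_1(\lambda^1)\circ\dots\circ\mathsf L_{p-1}(\lambda^{p-1}),$$
where $\lambda$ is a tuple of partitions and $\mathsf L_d(\lambda^d)$ is a composition factor of $\mathsf L_d^{\circ|\lambda^d|}$. For a composition $a$, the word $\mathbf i^d(a_1)\mathbf i^d(a_2)\cdots$ has multiplicity $\prod_l(a_l!)^p\cdot\dim L(\lambda^d)_a$ in $\mathsf L_d(\lambda^d)$ [KM, Theorems 2 and 10].

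We need this formula for several colors. For a tuple of compositions $a=(a^1,\dots,a^{p-1})$, let $\mathbf i(a)$ be the concatenation of the segments $\mathbf i^d(a^d_l)$. Put $c(a)=\prod_{d,l}(a_l^d!)^p$. Then
$$\dim1_{\mathbf i(a)}\mathsf L(\lambda)=c(a)\prod_d\dim L(\lambda^d)_{a^d}.\tag{3}$$

To see this, note that words of $\mathsf L_d(\lambda^d)$ are shuffles of words of $\mathsf L_d$. They are admissible, and each nonempty prefix with content in $\mathbb Z\eta$ ends in $p-d$. In a shuffle giving $\mathbf i(a)$, admissibility forces each factor to contribute a multiple of $\eta$ to each initial union of segments, hence to each segment. A nonempty contribution to $\mathbf i^d(a^d_l)$ then ends in $p-d$, so it comes from the $d$th factor. Thus only one shuffle contributes, which proves (3).

### Proof of Theorem 4.1

Tensoring with $\det^p$ preserves $\mathcal B_n$ and multiplies $\psi[T]$ by $\prod_d\det(u_d)^d$. So it suffices to prove the theorem for polynomial modules on both sides.

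**Step 1: the case $n_p=0$.** If $T(\mu)\in\mathcal B_n$, then no exponent $\mu_j+N-j$ is divisible by $p$. In particular no $p$ exponents are consecutive. Hence
$$\text{if }n_p=0,\text{ every polynomial }T(\mu)\in\mathcal B_n\text{ has }\mu\ p\text{-regular and equals }F_NM_\mu.\tag{4}$$

Let $D$ range over the simple modules of the symmetric group block with core $\rho$ and weight $w$. For $D=D^\mu$ write $T_D=F_NM_\mu$. Let $\kappa$ be the residue content of $\rho$. The block containing $D^\rho$ is a matrix algebra, so
$$\operatorname{Res}_{\kappa,w\eta}D=D^\rho\boxtimes H_D$$
for some $R_{w\eta}$-module $H_D$.

The dimension of $1_{\mathbf w}H_D$ is the multiplicity of the projective cover of $D$ in $f_{\mathbf w}D^\rho$. By (K2), $H_D\ne0$. Next, $1_{\mathbf i}V^{\otimes r}$ contains $T_D$ with multiplicity $\dim1_{\mathbf i}D$. Take $\mathbf i=\mathbf j\mathbf w$ with $\mathbf j$ a word of $D^\rho$, use (K1), and divide by $\dim1_{\mathbf j}D^\rho$. For every word $\mathbf w$ of content $w\eta$ we get
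$$f_{\mathbf w}\Delta_n=\sum_D\dim(1_{\mathbf w}H_D)\,[T_D].\tag{5}$$

*Claim.* If $\psi[T_D]\ne0$, then $H_D$ is simple imaginary, and it determines $D$ among such modules.

Let $\mathbf j'$ be a prefix of a word of $D$. Then $T_D$ lies in the ideal generated by $1_{\mathbf j'}V^{\otimes|\mathbf j'|}$. By Lemma 3.2(a), $f_{\mathbf j'}\Delta$ is nonzero and has weight $\le n$. By (1), all words of $H_D$ are admissible.

Choose a simple submodule $H\subset H_D$. By adjunction, $D$ is a quotient of $D^\rho\circ H$. Consider a shuffle of a word of $D^\rho$ with a word of $H$ whose first $|\rho|$ letters have content $\kappa$. These letters consist of a prefix $\mathbf j'$ of the first word and a prefix $\mathbf w'$ of the second.

The weight of $f_{\mathbf j'}\Delta$ is $\le n$. The operator $f_{\mathbf w'}$ does not increase any partial sum of a weight, and the total weight is $n$. Therefore $f_{\mathbf j'}\Delta$ already has weight $n$. It is a nonzero combination of vectors $\Delta s_\mu$ with $\mu$ of core $\rho$, so $|\mathbf j'|\ge|\rho|$. Thus $\mathbf w'$ is empty.

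It follows that $\operatorname{Res}_{\kappa,w\eta}(D^\rho\circ H)=D^\rho\boxtimes H$. Hence $H_D=H$, and $D$ is the only composition factor of $D^\rho\circ H$ with nonzero restriction. By (K3), $H$ is imaginary. This proves the claim.

For these $D$, write $H_D=\mathsf L(\lambda_D)$. Apply $\psi$ to (5) with $\mathbf w=\mathbf i(a)$. By (3), Lemma 3.2(d) and (F2),
$$\sum_{D:\ \psi[T_D]\ne0}\Big(\prod_d\dim L(\lambda_D^d)_{a^d}\Big)\psi[T_D]
=\prod_{d,l}e_{a^d_l}(u_d)
=\sum_\lambda\prod_d\Big(\dim L(\lambda^d)_{a^d}\ t_{(\lambda^d)'}(u_d)\Big).$$
The functions $a\mapsto\prod_d\dim L(\lambda^d)_{a^d}$ are linearly independent, and the $\lambda_D$ are distinct. So $\psi[T_D]=\prod_dt_{(\lambda_D^d)'}(u_d)$, and every nonzero product of this form occurs exactly once. With (4), this finishes Step 1.

**Step 2: the general case.** Put $m=n_p$, $\bar N=N-pm$ and $\bar n=n-(m,\dots,m)$. The shapes $n$ and $\bar n$ have the same core $\rho$.

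Let $g=\bar g\cup\bigcup_{s=1}^my_s\sigma_p$ with $\bar g\in\Omega_{\bar N}$. Since $\prod_{a\in y\sigma_p}(1+a\xi)=1+y^p\xi^p$, formula (F2) gives
$$\sum_\mu t_\mu(g)\ell_{\mu'}(\xi)=\sum_{\alpha,\gamma}t_\alpha(\bar g)\,t_\gamma(y_1^p,\dots,y_m^p)\,\ell_{\alpha'}(\xi)\,\ell_{\gamma'}(\xi^p).\tag{6}$$

By linkage, $\ell_\lambda$ lies in the span of the Schur functions having the same core as $\lambda$. By the Murnaghan–Nakayama rule, this span is preserved by multiplication by symmetric functions in $\xi^p$. So (6) remains true when $\mu$ and $\alpha$ are restricted to have core $\rho$.

By (4), the $\alpha$ which then contribute are $p$-regular. Steinberg's theorem gives $\ell_{\alpha'}(\xi)\ell_{\gamma'}(\xi^p)=\ell_{\alpha'+p\gamma'}(\xi)$, and these partitions are distinct for distinct pairs $(\alpha,\gamma)$.

Now take $g$ to be a generic union of strings of shape $n$, and compare coefficients. The case $\mu=\rho$ gives $s_\rho(g)=s_\rho(\bar g)$. Dividing by this and using Lemma 3.2(b), we obtain
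$$\psi_n[T(\mu)]=\psi_{\bar n}[T(\alpha)]\ t_\gamma(u_p)$$
whenever $\mu'=\alpha'+p\gamma'$ with $T(\alpha)\in\mathcal B_{\bar n}$ polynomial and $\gamma$ having at most $m$ rows. Every such pair gives a $\mu$ with core $\rho$ and at most $N$ rows. For all other $\mu$ we obtain $\psi_n[T(\mu)]=0$. Step 1 completes the proof. ∎

## 5. Proof of Theorem B

Extend $\Psi$ additively, with $\Psi T=0$ when $\psi[T]=0$. Define the ideal $P(g_\bullet)$ of $\mathrm{Tilt}\,Z$ in the same way as $P(g)$. An indecomposable $\boxtimes_d\tau_d$ lies in $P(g_\bullet)$ exactly when $\tau_d\in P(g_d)$ for some $d$.

For an ideal $I$, the class $\Psi I$ is closed under sums and summands by Theorem 4.1. Its characters span an ideal of $R(Z)$ by Lemma 3.2(c). So $\Psi I$ is an ideal. For $g$ of shape $n$, (2) becomes
$$I\subset P(g)\iff\Psi I\subset P(g_\bullet).\tag{7}$$

For $T\in\mathcal B_n$ and any tilting $U$, we have $[T\otimes U]\in U(\mathfrak g)[T]$. By Lemma 3.2(c), $\operatorname{ch}\Psi(T\otimes U)$ is a multiple of $\operatorname{ch}\Psi T$. This gives the first equality below. The second follows from it, from (7), and from the surjectivity in Theorem 4.1:
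$$\Psi\langle T\rangle=\langle\Psi T\rangle\quad(T\in\mathcal B_n),\qquad\Psi P(g)=P(g_\bullet).\tag{8}$$

**Proposition 5.1.** If $P(g)\subset P(h)$, then the shape of $h$ is $\le$ the shape of $g$. If the shapes are equal, then
$$P(g)\subset P(h)\iff P(g_d)\subset P(h_d)\text{ for all }d.$$

*Proof.* Let $h$ have shape $\nu$. Then $\mathcal B_\nu\not\subset P(h)$ by (2), since $\psi_\nu(\Delta_\nu)=1$. Lemma 3.2(a) gives the first assertion. The second follows from (7) and (8). ∎

**All primes have the form $P(g)$.** First, $P(g)$ is prime. If $T,T'\notin P(g)$, then $\langle T\rangle$ and $\langle T'\rangle$ contain modules whose characters do not vanish at $g$. Their product lies in $\langle T\otimes T'\rangle$.

Let $I$ be a proper ideal, and consider the common zero set of its characters in the affine variety $\Omega_N$. On each irreducible component choose a point $g^{(j)}$ such that every tilting character vanishing at $g^{(j)}$ vanishes on that component. This is possible because there are only countably many tilting characters.

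Clearly $I\subset\bigcap_jP(g^{(j)})$. If $T$ lies in this intersection, the Nullstellensatz puts a power of $\operatorname{ch}T$ in the span of the characters of $I$. So a tensor power of $T$ lies in $I$, and hence $T\in I$. Thus $I=\bigcap_jP(g^{(j)})$. If $I$ is prime, it equals one of the terms.

**The type of a point.** For a word $w$ in $\{1,\dots,p\}$, define $g_w$ recursively by $g_{wd}=(g_w)_d$. Since $|g_w|=\sum_dd\,|g_{wd}|$, the sum of the $|g_w|$ over words of length $r$ is nonincreasing in $r$. Once it is constant, $g_{wd}=\varnothing$ for all $d>1$.

For such an $r$, let $X(g)$ be the type containing $w11\cdots$ with multiplicity $|g_w|$, for each $w$ of length $r$. It has size $N$. Knowing $X(g)$ is equivalent to knowing all the numbers $|g_w|$.

For these long words $w$, no ratio of two distinct values in $g_w$ is a root of unity of $p$-power order. So no Steinberg character vanishes at $g_w$, and $P(g_w)=0$ by (F4). Repeated use of Proposition 5.1, in both directions, now gives
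$$P(g)=P(h)\iff X(g)=X(h).$$

**Every type occurs.** We show that $X(g_X)=X$. Let $X_d$ be the multiset of tails $(d_1,d_2,\dots)$ of the members of $X$ starting with $d$. The multiset $g_X$ is a union of strings $e^{\pi i\epsilon/p}\sigma_{d_0}$, where $\epsilon=\sum_{r\ge1}h_r/p^r\in(-1,1)$.

Suppose two of these strings, with data $(d,\epsilon)$ and $(d',\epsilon')$, have the same $p$th power. Then $\epsilon-\epsilon'\equiv d-d'\pmod2$. So either $\epsilon=\epsilon'$ and $d-d'$ is even, or $|\epsilon-\epsilon'|=1$ and $d-d'$ is odd. In both cases the shorter string is contained in the longer.

Hence $k_d(\zeta)-k_{d+1}(\zeta)$ counts the strings of length $d$ with $p$th power $\zeta$. This says that $(g_X)_d=g_{X_d}$. Iterating gives $X(g_X)=X$.

**Cells.** For indecomposable $T$, the largest ideal not containing $T$ is $Q_T=\{U:T\notin\langle U\rangle\}$. Two indecomposables lie in the same cell exactly when these ideals agree. Since $Q_T$ is an intersection of ideals $P(g)$, one of which omits $T$, it equals some $P(g)$.

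Call an ideal *isolated* if it has the form $Q_T$. We claim that $P(g)$ is isolated exactly when $P(g_\bullet)$ is.

Suppose $P(g)=Q_T$. By (7), there is an indecomposable $T'\in\langle T\rangle\cap\mathcal B_n$ with $\Psi T'\notin P(g_\bullet)$. Every indecomposable outside $P(g_\bullet)$ is $\Psi T''$ for some $T''\in\mathcal B_n$ outside $P(g)$. Then $T'\in\langle T\rangle\subset\langle T''\rangle$, so $\Psi T'\in\langle\Psi T''\rangle$ by (8). Hence $P(g_\bullet)=Q_{\Psi T'}$.

Conversely, suppose $P(g_\bullet)=Q_{\Psi T}$ with $T\in\mathcal B_n$ indecomposable. By (7) and the uniqueness in Theorem 4.1,
$$I\not\subset P(g)\iff\Psi T\in\Psi I\iff T\in I.$$
So $P(g)=Q_T$, which proves the claim.

The ideal $P(g_\bullet)$ is isolated exactly when all the $P(g_d)$ are. Iterating reduces the question to the zero ideals of the categories $\mathrm{Tilt}\,GL_m$, where $m$ runs over the multiplicities in $X(g)$.

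For $m\le1$ the zero ideal is isolated. For $m\ge2$, the points $h$ having two entries whose ratio is a nontrivial $p$-power root of unity are Zariski dense. They have $P(h)\ne0$ by the classification above. Thus no indecomposable lies in every nonzero ideal, and the zero ideal is not isolated. So $P(g)$ is isolated exactly when $X(g)$ is multiplicity-free. ∎

## 6. Proof of Theorem A

### The case $\delta\notin\mathbb F_p$

For $U=E^{\otimes r}\otimes E^{*\otimes r}$, the Gram matrix of the composition pairing $\operatorname{Hom}(U,\mathbf 1)\times\operatorname{Hom}(\mathbf 1,U)\to k$ is the matrix of multiplication on $kS_r$ by
$$\sum_{w\in S_r}\delta^{\mathrm{cycles}(w)}w=\prod_{i=1}^r(\delta+J_i).$$
The Jucys–Murphy elements $J_i$ have eigenvalues in $\mathbb F_p$, so the pairing is nondegenerate. It is then nondegenerate for every object $U$. For $M\ne0$, the coevaluation $\mathbf 1\to M\otimes M^*$ therefore splits, so $\langle M\rangle=\mathcal D_\delta$.

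### The ideals $P_X$

Assume now that $\delta\in\mathbb F_p$. All ranks and sizes in this section are congruent to $\delta$. For a type $X$, put
$$P_X=\{M\in\mathcal D_\delta:\operatorname{ch}(F_{|X|}M)(g_X)=0\}.$$

Choose $b$ large, and consider the tilting $SL_2^b$-module
$$W_X=\bigoplus_{d\in X}\ \boxtimes_{r=0}^{b-1}T(d_r-1).$$
The restriction of $F_{|X|}M$ along $SL_2^b\to GL(W_X)$ is tilting. The number $\operatorname{ch}(F_{|X|}M)(g_X)$ is the value of its character at $(e^{\pi i/p},\dots,e^{\pi i/p^b})$. This is nonnegative by (F1), so $P_X$ is a prime ideal. It is nonzero because $F_{|X|}$ kills some $M_\mu$.

The defining functor $\mathrm{Tilt}\,SL_2\to\mathrm{Ver}_{p^r}$, written $T\mapsto T^{[r]}$, kills exactly those $T(a)$ with $a\ge p^r-1$. By the tensor product theorem of [BEO], the simple objects of $\mathrm{Ver}_{p^\infty}$ are, without repetition, the products $\bigotimes_rT(d_r-1)^{[r+1]}$ with $d_0<p$.

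Thus reduced types $X$ parametrize semisimple objects $Y_X$, with $\dim Y_X=|X|$ in $k$. The object $Y_X$ is the image of $W_X$ under the resulting tensor functor from $\mathrm{Tilt}\,SL_2^b$. By (F1) and the universal property of $\mathcal D_\delta$,
$$\mathcal I(Y_X)=P_X.$$

Next let $N=\bar N+pm$. The natural module of $GL_{pm}$ lies in $\mathcal N=\mathcal N_{(m,\dots,m)}$, because the elements of $\sigma_p$ sum to zero. Restrict to $GL_{\bar N}\times GL_{pm}$ and work modulo the ideal $J$ generated by $\mathbf 1\boxtimes\mathcal N$. There $V$ becomes the natural module of the first factor. The universal property and the Krull–Schmidt theorem give
$$\operatorname{Res}F_NM\cong(F_{\bar N}M\boxtimes\mathbf 1)\oplus(\text{an object of }J).\tag{9}$$
In particular $P_X=P_{\bar X}$, where $\bar X$ is obtained from $X$ by deleting the members with $d_0=p$.

**Lemma 6.1.** For a type $X$ of size $N$, we have $F_N^{-1}P(g_X)=P_X$.

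*Proof.* The inclusion $\subset$ is clear. For the converse, first let $X$ be reduced, so that the shape $n$ of $g_X$ has $n_p=0$.

The span $K$ of the $[F_NM]$, $M\in P_X$, is weight-graded, stable under $x^{\pm1}$, and killed by $\mathrm{ev}_{g_X}$. By Lemma 3.1, $\psi(K)$ vanishes at $(g_X)_\bullet$.

Let $T\in\mathcal B_n$ be an indecomposable in the ideal generated by $F_NP_X$. Twisting by a power of $\det^p$ does not affect the vanishing of $\psi[T]$ at a point, so assume $T$ is polynomial. By (4), $T=F_NM_\mu$ for some $\mu$. By Lemma 2.1, $M_\mu\in P_X$, so $[T]\in K$. Now (2) gives $F_NP_X\subset P(g_X)$.

For general $X$, consider the ideal of $\mathrm{Tilt}(GL_{\bar N}\times GL_{pm})$ generated by $J$ and $P(g_{\bar X})\boxtimes\mathbf 1$, where $\bar N=|\bar X|$. Its characters vanish at $(g_{\bar X},g_{X\setminus\bar X})$. So its preimage under restriction lies in $P(g_X)$. By (9) and the reduced case, this preimage contains $F_NP_X$. ∎

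**Lemma 6.2.** A reduced type $X$ is determined by $P_X\cap\mathcal S$. For reduced types $X,X'$ of equal size,
$$P_X\subset P_{X'}\iff P(g_X)\subset P(g_{X'}).$$

*Proof.* Let $N=|X|$, and let $\rho$ be the core attached to the shape of $g_X$. Since $n_p=0$, the exponent $0$ does not occur in $\Delta_n$. So $\rho$ has exactly $N$ rows. By (2) and Lemma 6.1, $M_\rho\notin P_X$. Hence $N$ is the largest number of rows of a $\mu$ with $M_\mu\notin P_X$.

Now suppose $|X'|=N$ and $P(g_X)\not\subset P(g_{X'})$. By (2), some indecomposable in $P(g_X)\setminus P(g_{X'})$ lies in $\mathcal B_\nu$, where $\nu$ is the shape of $g_{X'}$. After twisting, it is $F_NM_\mu$ by (4). Then $M_\mu\in P_X\setminus P_{X'}$ by Lemma 6.1. Both assertions follow, using Theorem B. ∎

**Lemma 6.3.** For a nonzero ideal $I\subset\mathcal D_\delta$, the reduced types $X$ with $I\subset P_X$ have bounded size.

*Proof.* By (F3), (F4) and Lemma 2.1, $I$ contains some $M_\mu$. Put $r=|\mu|$, and lift $\varepsilon_\mu$ to characteristic zero. The Frobenius formula expresses the character in power sums:
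$$\operatorname{ch}F_NM_\mu=\sum_{\lambda\vdash r}a_\lambda\mathsf p_\lambda.$$
The $a_\lambda$ are independent of $N$, and $a_{(1^r)}=\dim(kS_r\varepsilon_\mu)/r!>0$.

Let $X$ be reduced of size $N$. Clearly $|\mathsf p_j(g_X)|\le N$ for all $j$. The contribution of $d\in X$ to $\mathsf p_1(g_X)$ is $\prod_l\sum_{h_l}\cos(\pi h_l/p^{l+1})$. The factor with $l=0$ is $\sin(\pi d_0/p)/\sin(\pi/p)\ge d_0/p$. Each factor with $l\ge1$ is at least $d_l\cos(\pi/2^{l+1})$. Viète's product gives
$$\mathsf p_1(g_X)\ge\frac{2N}{\pi p}.$$
So the term $a_{(1^r)}\mathsf p_1^r$ is at least a positive constant times $N^r$, while the other terms are $O(N^{r-1})$. Hence $M_\mu\notin P_X$ for large $N$. ∎

### Conclusion

Let $I$ be a nonzero proper ideal. Let $I_N$ be the preimage under $F_N$ of the ideal generated by $F_NI$. By Theorem B and Lemma 6.1, $I_N$ is a finite intersection of ideals $P_X$ with $X$ reduced. It contains $I$. By Lemma 2.1, an indecomposable $M\in I_N$ with $F_NM\ne0$ lies in $I$.

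Let $N_0$ be a bound as in Lemma 6.3, and let $M\notin I$ be indecomposable. Choose $N$ with $F_NM\ne0$. Then $M\notin I_N$, so $M\notin P_X$ for some reduced $X$ with $I\subset P_X$. Thus $F_{|X|}M\ne0$ and $|X|\le N_0$. By (9), $F_{N_0}M\ne0$, so $M\notin I_{N_0}$. We conclude that $I=I_{N_0}$.

Therefore $I$ is a finite intersection of ideals $P_X$. After redundant terms are removed, the terms are exactly the minimal primes over $I$. This proves (2) of Theorem A. If $I$ is prime, there is only one term, and Lemma 6.2 gives (1).

For (3), let $M$ be indecomposable with $F_NM\ne0$. By Lemma 2.1, $Q_M=F_N^{-1}Q_{F_NM}$. By Theorem B and Lemma 6.1, this is $P_{\bar X}$ for a multiplicity-free $X$.

Conversely, let $X$ be reduced and multiplicity-free. Section 5 gives $P(g_X)=Q_T$ for some $T\in\mathcal B_n$. After twisting, $T=F_{|X|}M_\mu$ by (4). Hence $P_X=Q_{M_\mu}$. ∎

**Example.** Let $p\ge3$ and $\delta=6$, and omit trailing ones from sequences. Take
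$$X=\{(1,2),(2),(2)\},\qquad X'=\{(1),(1),(2,2)\}.$$
By Proposition 5.1 and Lemma 6.2, $P_X$ and $P_{X'}$ are incomparable. So, unlike in characteristic zero, the ideals need not form a chain and need not be prime.

## 7. Inductive systems

An *inductive system* $\Phi$ consists of a nonempty set of simple $kS_r$-modules for each $r$, such that the set for $r$ is the set of composition factors of the restrictions of the set for $r+1$. By [Co3, §2.1], the T-indecomposable systems correspond to the prime ideals $P$ of $\mathcal S$ not containing $E$, through $D^\mu\in\Phi\iff M_\mu\notin P$. An object $Y\ne0$ of a symmetric tensor category gives the system $\Phi_Y=\{D^\mu:\varepsilon_\mu Y^{\otimes|\mu|}\ne0\}$.

**Corollary C.** The map $Y\mapsto\Phi_Y$ is a bijection from isomorphism classes of nonzero semisimple objects of $\mathrm{Ver}_{p^\infty}$ to T-indecomposable inductive systems other than the system of all simple modules.

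The idea of comparing ideals of $\mathcal S$ with ideals of the whole tilting category is from [Co3].

*Proof.* Injectivity is Lemma 6.2, whose proof recovers $X$ without knowing $\delta$.

We first show that a polynomial module $T(\mu)$ in the image of $F_N$ has $\mu$ $p$-regular. Suppose not. Then $N\ge p$, and $\mu'_a-\mu'_{a+1}\ge p$ for some $a\ge1$. Define $\alpha$ by $\alpha'=\mu'-p(1^a)$. It has at most $N-p$ rows, and $\ell_{\mu'}$ occurs in $\ell_{\alpha'}(\xi)\ell_{(1^a)}(\xi^p)$. By (6) with $m=1$, the coefficient of $y^{pa}$ in $t_\mu(\bar g\cup y\sigma_p)$ is a nonzero function of $\bar g$. But this character value is independent of $y$ by (9), a contradiction.

Now let $P$ be a nonzero prime ideal of $\mathcal S$ not containing $E$. By [BaK, Proposition 5.2], the partitions in a proper inductive system have a bounded number of rows. Choose $M_\lambda\notin P$ whose number of rows $N$ is maximal, and take $\delta=N$. Then $P$ contains every object of $\mathcal S$ killed by $F_N$.

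Let $I$ be the ideal of $\mathrm{Tilt}\,GL_N$ generated by $F_NP$. We claim that $P=\mathcal S\cap F_N^{-1}I$. Suppose $M\in P$, $M'\in\mathcal S$ and $F_NM'\in\langle F_NM\rangle$. Since $\lambda_N\ge1$, the module $F_N(M^*\otimes M_\lambda^{\otimes j})$ is polynomial for large $j$. By the preceding observation, it is $F_NM''$ for some $M''\in\mathcal S$.

By Lemma 2.1, $F_N(M'\otimes M_\lambda^{\otimes j})$ is a summand of $F_N(M\otimes M''\otimes M')$. By (F3), $M'\otimes M_\lambda^{\otimes j}\in P$. As $P$ is prime, $M'\in P$. This proves the claim.

By Theorem B and Lemma 6.1, $P$ is a finite intersection of ideals $P_X\cap\mathcal S$ with $X$ reduced. Being prime, it equals one of them. Finally $X\ne\varnothing$, because $E\notin P$. ∎
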